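\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Comp}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Un}{\mathrm U}

\begin{document}

\title{Equations of nonzero degree can be solved over every C*-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Equations over C*-algebras, degree, simple C*-algebras, generators, real rank}

\begin{abstract}
Operator equations which have matrix solutions because their degree is nonzero
are shown to be solvable over every unital C*-algebra. In particular, the
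Gerstenhaber--Rothaus theorem and Brouwer's fixed point theorem hold with
arbitrary operator coefficients. The method also yields a simple separable
properly infinite C*-algebra of infinite real rank, in which generators are not dense.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GR}, Gerstenhaber and Rothaus computed a mapping degree to show that
every nonsingular system of equations with coefficients in $\Un(N)$ has a
solution in $\Un(N)$. Intersection theory on spaces of matrices has since become
a basic source of examples of C*-algebras. It gives Villadsen's simple algebras
of high stable rank and real rank (\cite{Vill}), Toms's algebra without uniform
property $\Gamma$ (\cite{Toms}), and the simple separable C*-algebra of Elliott,
Li, and Niu which is not singly generated (\cite{ELN}), where each approximate
generator is forced to have a one-dimensional reducing subspace. All of these
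arguments need matrix models. For instance, the theorem of \cite{GR} passes to
MF algebras and to hyperlinear groups (\cite{Pestov}; see \cite{KT} and \cite{NT}
for more general equations), but it says nothing about coefficients which generate
the Cuntz algebra $\mathcal O_2$. Nor can one simply repeat the argument in
infinite dimensions, as the unit ball of Hilbert space has Lipschitz self-maps
without even approximate fixed points (\cite{LS}). The purpose of this note is to
show that, for solving equations, matrix models are nevertheless unnecessary:
every system of nonzero degree can be solved over every C*-algebra
(Theorem \ref{transfer}).

To state the main instances, recall that the \emph{content} of a word
$w\in \Un(A)*\mathbb F_m$ is the element of the free group $\mathbb F_m$ obtained
by deleting its coefficients. Words $w_1,\dots,w_n$ form a \emph{nonsingular}
system if the images of their contents in $\mathbb Z^m$ are linearly independent.
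Denote by $P_m$ the universal unital C*-algebra generated by $m$ self-adjoint
contractions. Throughout, C*-algebras, inclusions, and free products are unital,
and free products of C*-algebras are full.

\begin{thm}\label{main}
Let $A$ be any C*-algebra. Each of the following problems has a solution in some
C*-algebra $B\supseteq A$.
\begin{enumerate}
\item Given a nonsingular system $w_1,\dots,w_n\in\Un(A)*\mathbb F_m$, find
unitaries $u_1,\dots,u_m$ with $w_1(u)=\cdots=w_n(u)=1$.
\item Given $w\in\Un(A)*\mathbb F_m$ with nontrivial content, find unitaries
$u_1,\dots,u_m$ with $w(u)=1$.
\item Given self-adjoint contractions $y_1,\dots,y_m\in A*P_m$, find self-adjoint
contractions $x_1,\dots,x_m$ with $y_j(x)=x_j$ for all $j$.
\end{enumerate}
\end{thm}

The equation $uau^{-1}=b$ shows that the condition on the content cannot be
dropped. For $A=\mathrm C^*_r(G)$, statement (1) gives the Kervaire--Laudenbach
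conjecture, in Howie's form for systems (\cite{Howie}); see Corollary \ref{groups}.
I understand that a proof of that conjecture has recently been announced by OpenAI
(\cite{OAI-groups}), and I claim only a new proof of the corollary. Theorem
\ref{main} asks for more than a solution in an overgroup of $\Un(A)$, since the
linear structure and the norm of $A$ have to be preserved.

The idea of the proof is to compress the coefficients to a finite-dimensional
subspace and to solve the compressed equations. The compression is inaccurate at
the edge of the subspace, and the solution may well send a given vector there. So
the subspace must be found together with the solution, in such a way that it almost
contains the images of the given vector under all short words in the coefficients
and the solution. Once finitely many scalars are fixed, this is a linear equation
$LU=b$ for an orthonormal frame $U$. Where $L$ is invertible, what remains is a
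finite-dimensional problem of nonzero degree. Its solutions might escape, during a
homotopy, to the region where $L$ is not invertible. To prevent this, we add to $b$
a small term on which $L^{-1}$ nearly attains its norm. Then $U$ becomes too long
to be orthonormal before $L$ can cease to be invertible.

The method also carries obstructions of the kind used in \cite{Vill} and \cite{ELN}
over to properly infinite algebras. When separable, these are singly generated (see
\cite{Nagisa}), and one may ask whether their generators are dense, as they are in
simple algebras with a trace, real rank zero, and strict comparison (\cite{ELN2};
see also \cite{BCC}). Purely infinite simple C*-algebras have real rank zero
(\cite{Zhang}), and R{\o}rdam's infinite simple algebra does not (\cite{Ror}), but I
know of no earlier properly infinite C*-algebra of real rank greater than one.

\begin{thm}\label{simple}
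There is a simple separable C*-algebra $B\supseteq\mathcal O_2$ of infinite real
rank. It is singly generated, but there is no $m$ for which the generating
$m$-tuples are dense in $B_{\mathrm{sa}}^m$.
\end{thm}

\section{Subspaces adapted to a system of equations}\label{construction}

This section contains the construction on which everything else depends. For a
Hilbert space $H$, write $H^\infty=H\oplus H\oplus\cdots$, identify $H$ with the
first summand, and let operators on $H$ act diagonally on $H^\infty$. For vectors
$w$ and $\eta$, write $w\eta^*$ for the operator
$\zeta\mapsto\langle\zeta,\eta\rangle w$. Set $\rho(t)=\max\{-1,\min\{1,t\}\}$.

\subsection{Euler numbers}
Consider an oriented real vector bundle over an oriented manifold, with rank equal
to the dimension of the manifold. A continuous section with compact zero set has an
Euler number, the signed count of the zeros of a transverse approximation. This
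number vanishes if there are no zeros, and it depends only on the section near its
zero set. It is the Brouwer degree when computed in an oriented chart over which the
bundle is trivialized. It is unchanged by a homotopy whose total zero set is compact.
(See Chapter 5 of \cite{Hirsch}.)

\subsection{Systems of matrix equations}
Fix integers $k$ and $m$, the numbers of coefficients and of unknowns, and a real
number $r\geq1$. Denote by $S_N$ the real vector space of self-adjoint $N\times N$
matrices. Denote by $\Delta_N$ the compact set of pairs $(X,c)$, where $X\in S_N^k$
is a tuple of contractions and $c\in\Comp^N$ has length at most one. The group
$\Un(N)$ acts on matrices by conjugation and on vectors by multiplication.

A \emph{system of size $N$} is a continuous equivariant map
$$F:\Delta_N\times\Omega\to S_N^m$$
with compact zero set, where $\Omega\subseteq S_N^m$ is an invariant open set of
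tuples whose entries have norm at most $r$. The \emph{degree} of $F$ is the Brouwer
degree at $0$ of the map $F(0,0,\cdot):\Omega\to S_N^m$. An unknown which is not
self-adjoint will be treated as two unknowns, its real and imaginary parts.

\subsection{The construction of the subspace}
By a \emph{word} we shall mean, in this section, a monomial (possibly empty) in
$k+m$ noncommuting letters.

\begin{prop}\label{subspace}
For every $\ell\geq1$ there is $N$ with the following property. Let $F$ be a system
of size $N$ with nonzero degree, let $h_1,\dots,h_k$ be self-adjoint contractions on
a Hilbert space $H$, let $\xi\in H$ be a unit vector, and let $0<\eps\leq1$. Then
there are an isometry $U:\Comp^N\to H^\infty$, a unit vector $c\in\Comp^N$, and
$x\in\Omega$ such that, with $X_i=U^*h_iU$, one has $F(X,c,x)=0$ and
\begin{equation}\label{adapted}
\norm{\omega(h,UxU^*)\xi-U\omega(X,x)c}\leq\eps
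\end{equation}
for every word $\omega$ of length at most $\ell$.
\end{prop}

\begin{proof}
List all pairs consisting of an index in $\{1,\dots,k\}$ and a word of length less
than $\ell$ as $(i(j),\omega_j)$, $j=1,\dots,N-1$. This defines $N$. Number the
standard basis of $\Comp^N$ from $0$ to $N-1$, and set
$$\delta=\frac{\eps}{8\ell r^\ell},\qquad K=\frac{4\sqrt N}{\delta},\qquad R=r^\ell+2.$$

\subsubsection*{The linear equation}
Let $C$ be a matrix with columns $C_0,\dots,C_{N-1}\in\Comp^N$, and let $D$ be a matrix
with columns $D_1,\dots,D_{N-1}\in\Comp^N$. On the space of operators
$Y:\Comp^N\to H$, with the Hilbert--Schmidt norm $\norm{\cdot}_2$, define a bounded
operator $L=L(C,D)$ by declaring the columns of $LY$ to be
$$YC_0\qquad\text{and}\qquad YC_j-h_{i(j)}YD_j,\quad j=1,\dots,N-1.$$
The same formula defines $L$ on operators $\Comp^N\to H^\infty$, where it acts
separately on each summand. For $g\in\Un(N)$,
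\begin{equation}\label{gauge}
L(gC,gD)(Yg^*)=L(C,D)Y.
\end{equation}
Hence the invertibility of $L$, the norm $\norm{L^{-1}}$, and the number
$\norm{L^{-1}Y}_2$ for a fixed $Y$ depend only on the orbit of $(C,D)$. Moreover,
$\Un(N)$ acts freely on the invariant open set
$$W=\{(C,D): L\text{ is invertible and }\norm{L^{-1}}<K\}.$$
Indeed, if $g$ fixes $(C,D)\in W$, then \eqref{gauge} gives $Yg^*=Y$ for every $Y$.

Let $\Sigma$ be the set of pairs $(C,D)$ such that all columns have length at most
$R$, $L$ is invertible, and $\norm{L^{-1}}\leq K$. A limit of invertible operators
with uniformly bounded inverses is invertible, so $\Sigma$ is compact. So is its
subset $\Sigma_K$ defined by $\norm{L^{-1}}=K$.

Choose finitely many operators $f_1,\dots,f_p:\Comp^N\to H$ with
$\norm{f_\alpha}_2=1$ such that the invariant open sets
$$O_\alpha=\{(C,D):L\text{ is invertible and }\norm{L^{-1}f_\alpha}_2>K/2\}$$
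cover $\Sigma_K$. By averaging a partition of unity over $\Un(N)$, choose invariant
continuous functions $\lambda_\alpha\geq0$, vanishing outside $O_\alpha$, such that
$\sum\lambda_\alpha^2\leq1$, with equality on $\Sigma_K$. Set
$$f=f(C,D)=\lambda_1f_1\oplus\cdots\oplus\lambda_pf_p:\Comp^N\to H^p.$$
Then $\norm f_2\leq1$, and
\begin{equation}\label{excite}
f=0\ \text{ where }\norm{L^{-1}}\leq K/2,\qquad
\norm{L^{-1}f}_2>K/2\ \text{ on }\Sigma_K.
\end{equation}

Let $b:\Comp^N\to H\oplus H^N$ be the direct sum of the operator with columns
$\xi,0,\dots,0$ and $\delta$ times an isometry $\Comp^N\to H^N$. Define
$$\beta=b\oplus\delta f(C,D):\Comp^N\to H\oplus H^N\oplus H^p\subseteq H^\infty.$$
Then $\beta^*\beta\geq b^*b\geq\delta^2$, and the columns of $\beta$ satisfy
\begin{equation}\label{columns}
\norm{\beta_0-\xi}\leq2\delta,\qquad\norm{\beta_0}\geq1,\qquad
\norm{\beta_j}\leq2\delta\quad(j\geq1).
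\end{equation}
Wherever $L$ is invertible, set
$$U=U(C,D)=L^{-1}\beta.$$
This depends continuously on $(C,D)$, and $U(gC,gD)=U(C,D)g^*$ by \eqref{gauge}.

\subsubsection*{The finite-dimensional equations}
For $s\in[0,1]$, for $(C,D)$ with $L$ invertible, and for $x\in\Omega$, set
$$X_i=s\rho(U^*h_iU),\qquad c=\frac{C_0}{\max\{1,\abs{C_0}\}},$$
and define
$$\Psi_s(C,D,x)=\Big(U^*U-1,\ \big(D_j-s\,\omega_j(X,x)c\big)_{j=1}^{N-1},\ F(X,sc,x)\Big).$$
This is an equivariant map with values in $S_N\oplus(\Comp^N)^{N-1}\oplus S_N^m$.
It therefore defines a section of a vector bundle over the manifold
$(W\times\Omega)/\Un(N)$. The dimension of this manifold and the rank of the bundle
are both equal to $N^2+2N(N-1)+mN^2$. Since $\Un(N)$ is connected, orientations of
the vector spaces involved and of $\Un(N)$ orient the manifold and the bundle.

We claim that the total zero set of $(\Psi_s)$ in $[0,1]\times W\times\Omega$ is
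compact. At a zero, $U$ is an isometry and $\abs{D_j}\leq r^\ell$. The equation
$LU=\beta$ reads
\begin{equation}\label{linear}
UC_0=\beta_0,\qquad UC_j=h_{i(j)}UD_j+\beta_j\quad(j\geq1),
\end{equation}
so all columns of $C$ have length at most $R$. Thus $(C,D)\in\Sigma$. As $\Sigma$
and $F^{-1}(0)$ are compact, any sequence of zeros has a subsequence converging to
a zero with $(C,D)\in\Sigma$ and $x\in\Omega$. If this limit had $(C,D)\in\Sigma_K$,
then \eqref{excite} would give
$$\sqrt N=\norm U_2\geq\delta\norm{L^{-1}f}_2>\delta K/2=2\sqrt N.$$
So $(C,D)\in W$, which proves the claim. It follows that $\Psi_0$ and $\Psi_1$ have
the same Euler number.

\subsubsection*{The Euler number}
One has $\Psi_0=(U^*U-1,\,D,\,F(0,0,x))$. At a zero, $D=0$, so $L$ is right
multiplication by $C$, and $UC=\beta$. Hence $C^*C=\beta^*\beta\geq\delta^2$, and
$\norm{L^{-1}}\leq1/\delta<K/2$. By \eqref{excite}, $f$ vanishes near this point, and
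so $C^*C=b^*b$. Conversely, if $D=0$ and $C^*C=b^*b$, then $(C,D)\in W$, $f=0$, and
$U=bC^{-1}$ is an isometry.

Each orbit on which $C$ is invertible contains exactly one point at which $C$ is
positive definite. These points form a chart of the quotient which contains all
zeros of $\Psi_0$, and over which the bundle is trivialized. In this chart, $\Psi_0$
is the product of $F(0,0,\cdot)$ and the map
$$(C,D)\mapsto(U^*U-1,\,D).$$
The latter map has the single zero $((b^*b)^{1/2},0)$, near which it is smooth. For
$D=0$ its first component is $C^{-1}b^*bC^{-1}-1$, whose derivative at the zero is
$$S_N\ni Z\mapsto-(C^{-1}Z+ZC^{-1}).$$
This is invertible because $C$ is positive definite, so the zero is nondegenerate.
Therefore the Euler number of $\Psi_0$ is, up to sign, the degree of $F$. It is not
zero, and so $\Psi_1$ has a zero.

\subsubsection*{At a zero of $\Psi_1$}
Here $U$ is an isometry, $X_i=U^*h_iU$, $F(X,c,x)=0$, and $D_j=\omega_j(X,x)c$. By
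\eqref{columns} and \eqref{linear}, $c$ is a unit vector, $\norm{Uc-\xi}\leq4\delta$,
and $h_{i(j)}UD_j$ is within $2\delta$ of the range of $U$. Since $UX_i=UU^*h_iU$,
this says that
$$\norm{h_iU\omega(X,x)c-UX_i\,\omega(X,x)c}\leq2\delta$$
for every $i$ and every word $\omega$ of length less than $\ell$. Also
$(Ux_jU^*)U=Ux_j$. Thus, if $d_n$ denotes the largest value of the left side of
\eqref{adapted} over words of length $n$, then $d_0\leq4\delta$ and
$d_{n+1}\leq rd_n+2\delta$ for $n<\ell$. Consequently
$d_n\leq r^\ell(4+2\ell)\delta\leq\eps$ for $n\leq\ell$.
\end{proof}

\section{Equations over $A$}

\subsection{From matrices to C*-algebras}
Denote by $P(k,m,r)$ the universal C*-algebra generated by $k$ self-adjoint
contractions and $m$ self-adjoint elements of norm at most $r$. An element $p$ of it
can be evaluated at any such tuples $h$ and $x$ in any C*-algebra, and the value is
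written $p(h,x)$. Any expression built from the generators by $*$-algebra operations
and continuous functional calculus of self-adjoint elements defines such a $p$.

\begin{thm}\label{transfer}
Let $\mathcal R\subseteq P(k,m,r)$. Suppose that for every $N$ there is a system of
size $N$ with nonzero degree, each zero $(X,c,x)$ of which satisfies $p(X,x)=0$ for
all $p\in\mathcal R$. Then, for every C*-algebra $A$ and all self-adjoint
contractions $h_1,\dots,h_k\in A$, there are a C*-algebra $B\supseteq A$ and
self-adjoint elements $x_1,\dots,x_m\in B$ of norm at most $r$ such that $p(h,x)=0$
for all $p\in\mathcal R$.
\end{thm}

\begin{proof}
Let $Q=A*P(0,m,r)$, denote the generators of the second factor by
$z=(z_1,\dots,z_m)$, and let $J\subseteq Q$ be the closed ideal generated by the
elements $p(h,z)$, $p\in\mathcal R$. We must show that $A\to Q/J$ is injective.
Represent $A$ faithfully on $H$. It is enough to show that the vector state of each
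unit vector $\xi\in H$ extends to a state of $Q$ vanishing on $J$.

Let $E$ be a finite set of self-adjoint contractions in $A$, and let $\ell\geq1$.
Lengthen the tuple $h$ by the elements of $E$, and regard the given systems as
systems which do not depend on the additional coefficients. Proposition
\ref{subspace}, with $\eps=1/\ell$, provides $U$, $X$, $c$, and $x$. Represent $Q$ on
$H^\infty$ by letting $A$ act diagonally and sending $z_j$ to $Ux_jU^*$. Let
$\psi_{E,\ell}$ be the vector state of $\xi$ in this representation, and let $\psi$
be a weak* cluster point of the net $(\psi_{E,\ell})$. Then $\psi$ extends the given
state of $A$.

The ideal $J$ is the closed linear span of the elements $q=\omega\,p(h,z)\,\omega'$,
where $p\in\mathcal R$ and $\omega,\omega'$ are products of the $z_j$ and of
self-adjoint contractions of $A$. Once $E$ contains the contractions which occur,
the expression $q$ can also be evaluated at $(X,x)$, where its value is $0$.
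Approximating $p$ in $P(k,m,r)$ by polynomials and using \eqref{adapted}, also for
the empty word, one obtains
$$\psi_{E,\ell}(q)=\psi_{E,\ell}(q)-\langle q(X,x)c,c\rangle\longrightarrow0.$$
Hence $\psi$ vanishes on $J$.
\end{proof}

\subsection{Unitary equations and fixed points}
We shall use two classical results. The first is the degree formula of \cite{GR}: if
$v_1,\dots,v_n\in\mathbb F_n$ have matrix of exponent sums $M$, then the map
$(v_1,\dots,v_n):\Un(N)^n\to\Un(N)^n$ has degree $(\det M)^N$. The second is Lyndon's
identity theorem (\cite{Lyndon}): if $v\in\mathbb F_m$ is nontrivial and is not a
proper power, then the $1$-cycles traced by $v$ from the different vertices of the
Cayley graph of $\mathbb F_m/\langle\!\langle v\rangle\!\rangle$ are linearly
independent. The passage from (1) to (2) below is the covering argument of Nitsche
and Thom (\cite{NT}).

\begin{proof}[Proof of Theorem \ref{main}]
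\noindent{\em Nonsingular systems.}
After setting $m-n$ suitable unknowns equal to $1$, we may suppose that $m=n$ and
that the matrix $M$ of exponent sums has $\det M\neq0$. After enlarging $A$ to an
algebra $\mathrm B(H)$, we may suppose that the coefficients of the system are
$\exp(i\pi h_1),\dots,\exp(i\pi h_k)$, where the $h_i\in A$ are self-adjoint
contractions. Write $w_j(X;u)$ for the value of $w_j$ at $u$ when each $h_i$ is
replaced by $X_i$.

Take $r=2$. Let $\Omega$ be the set of $n$-tuples $z$ of complex $N\times N$ matrices
all of whose singular values lie in $(1/2,2)$. With $u_j=z_j\abs{z_j}^{-1}$, define
$$F(X,c,z)=\big(w_j(X;u)\abs{z_j}-1\big)_{j=1}^n.$$
By uniqueness of the polar decomposition, $F$ vanishes exactly when every $z_j$ is
unitary and every $w_j(X;z)$ is equal to $1$. So its zero set is compact. In polar
coordinates, $F(0,0,\cdot)+1$ is the product of the map $\Un(N)^n\to\Un(N)^n$ given by
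the contents of the $w_j$ and the identity map on the positive parts. Thus $F$ has
degree $(\det M)^N\neq0$. Now apply Theorem \ref{transfer} to the elements
$$z_j^*z_j-1,\qquad z_jz_j^*-1,\qquad w_j(X;z)-1,$$
where $z_j^{-1}$ is read as $z_j^*$.

\smallskip
\noindent{\em One equation with nontrivial content.}
Write the content as $v^d$, where $d\geq1$ and $v$ is not a proper power. Let
$\Gamma=\mathbb F_m/\langle\!\langle v\rangle\!\rangle$, with generators
$g_1,\dots,g_m$. Suppose that $A$ acts on a Hilbert space $H$, and that
$u_{j,\gamma}$, for $1\leq j\leq m$ and $\gamma\in\Gamma$, are unitaries on $H$. Let
$A$ act on the first factor of $H\otimes\ell^2(\Gamma)$, and define unitaries
$$u_j(\zeta\otimes\delta_\gamma)=u_{j,\gamma}\zeta\otimes\delta_{g_j\gamma}.$$
As the content of $w$ is trivial in $\Gamma$, the operator $w(u)$ preserves each
subspace $H\otimes\delta_\gamma$. It acts there as a word $w_\gamma$ in the
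$u_{j,\gamma'}$, with coefficients in $\Un(A)$. The unknowns $u_{j,\gamma'}$ correspond
to the edges of the Cayley graph of $\Gamma$, and the vector of exponent sums of
$w_\gamma$ is $d$ times the $1$-cycle traced by $v$ from $\gamma$. By Lyndon's theorem,
every finite set of the equations $w_\gamma=1$ is nonsingular, and so has a solution
over $A$ by (1). An ultraproduct of the resulting algebras contains $A$ and a
simultaneous solution of all of these equations. Represent this ultraproduct
faithfully on $H$. Then $w(u)=1$ in $B=\mathrm B(H\otimes\ell^2(\Gamma))$.

\smallskip
\noindent{\em Fixed points.}
Suppose first that the $y_j$ lie in the sub-C*-algebra generated by $P_m$ and finitely
many self-adjoint contractions $h_1,\dots,h_k\in A$. Lift the $y_j$ to self-adjoint
contractions $p_j\in P(k,m,1)$. Take $r=2$, let $\Omega$ be the set of tuples with all
entries of norm less than $2$, and define
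$$F(X,c,x)=\big(x_j-p_j(X,\rho(x))\big)_{j=1}^m,$$
where $\rho$ is applied to each entry. At a zero, every $x_j$ is a contraction. The
same holds if the $p_j$ are multiplied by $t\in[0,1]$, so $F$ is a system of degree
$1$. Theorem \ref{transfer} gives $x$ in some $B\supseteq A$ with $x_j=y_j(\rho(x))$.
Then the $x_j$ are contractions, and so $x_j=y_j(x)$.

In general, $y$ is a norm limit of tuples $y^{(n)}$ of the kind just considered. If
$y^{(n)}$ has a fixed point in $B_n\supseteq A$, then these fixed points together
define a fixed point of $y$ in $\prod B_n/\bigoplus B_n\supseteq A$.
\end{proof}

\begin{cor}\label{groups}
Let $G$ be a group, and let $w_1,\dots,w_n\in G*\mathbb F_m$ be a nonsingular system,
or a single word with nontrivial content. Then $G$ embeds in
$(G*\mathbb F_m)/\langle\!\langle w_1,\dots,w_n\rangle\!\rangle$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to $A=\mathrm C_r^*(G)$. A solution defines a homomorphism
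from the quotient group to $\Un(B)$ which is injective on $G$.
\end{proof}

\subsection{Real rank and generators}
Recall that a C*-algebra has real rank less than $m$ if the $m$-tuples $z$ of
self-adjoint elements with $\sum z_j^2$ invertible are dense (\cite{BP}). Already
Theorem \ref{main}(3) shows that $\mathcal O_2*P_m$ has real rank at least $m$: any
self-adjoint tuple within distance $1$ of the canonical generators of $P_m$ vanishes
in a nonzero quotient. A simple algebra has no such quotients, and we shall look for a
common approximate null vector instead. For this we need a fixed point theorem in
which the unknowns have rank one.

\begin{lem}\label{vectors}
Let $h_1,\dots,h_k$ be self-adjoint contractions on $H\neq0$, and let
$p_1,\dots,p_m\in P(k,2m+2,2)$. For a unit vector $\eta\in H^\infty$ and vectors
$w_1,\dots,w_m\in H^\infty$ of length at most $1/2$, set
$$y_j(\eta,w)=p_j(h,\eta\eta^*,w_1\eta^*,\dots,w_m\eta^*).$$
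Suppose that all of these operators have norm at most $1/2$. Then for every $\eps>0$
there are $\eta$ and $w$ such that $\norm{w_j-y_j(\eta,w)\eta}\leq\eps$ for all $j$.
\end{lem}

\begin{proof}
Denote by $\kappa$ the radial retraction of a Hilbert space onto its ball of radius
$1/2$. It is $1$-Lipschitz and commutes with linear isometries. Take as unknowns complex
matrices $e,t_1,\dots,t_m$ whose real and imaginary parts have norm less than $2$, and
define
$$F(X,c,e,t)=\Big(e-cc^*,\ \big(t_j-\kappa(p_j(X,e,t)c)\,c^*\big)_{j=1}^m\Big).$$
At a zero all the unknowns are contractions, and $F(0,0,\cdot)$ is the identity. So
$F$ is a system of degree $1$. Apply Proposition \ref{subspace} with any unit vector
$\xi$, and set
$$\eta=Uc,\qquad w_j=U\kappa(p_j(X,e,t)c).$$
Then $UeU^*=\eta\eta^*$ and $Ut_jU^*=w_j\eta^*$. Approximate the $p_j$ by polynomials.
If $\ell$ is large enough and the tolerance in \eqref{adapted} is small enough, then
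$Up_j(X,e,t)c$ is within $\eps$ of $y_j(\eta,w)\eta$. Apply $\kappa$ to both vectors.
The first becomes $w_j$, and the second is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
\noindent{\em The construction of $B$.}
Let $B_0$ be the free product of $\mathcal O_2$ and the universal C*-algebra generated
by self-adjoint contractions $x_1,x_2,\dots$. We shall adjoin further generators, and
attach to each generator a nonnegative integer, its \emph{allowance}. The two
generators of $\mathcal O_2$ have allowance $0$, and each $x_j$ has allowance $4$.

Suppose that $B_{n-1}$ has been defined. Choose an element $a_n\in B_{n-1}$ of norm one
of the form $q^*q$, where $q$ is a $*$-polynomial in the generators. There is an
integer $r_n\geq1$ such that, if each generator is represented by an operator and then
changed by an operator of rank at most its allowance, the value of $q^*q$ changes by an
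operator of rank at most $r_n$. Set $N_n=16r_n$. Let $B_n$ be the universal C*-algebra
generated by $B_{n-1}$ and elements $v_{n,1},\dots,v_{n,N_n}$ such that
\begin{equation}\label{full}
\sum_l v_{n,l}^*v_{n,l}\leq1,\qquad\sum_l v_{n,l}^*a_nv_{n,l}\geq\tfrac12.
\end{equation}
Give each $v_{n,l}$ the allowance $N_nr_n$.

Represent $B_{n-1}$ faithfully, with infinite multiplicity, on a separable Hilbert
space $K_n$. On $K_n\oplus K_n$, let $v_{n,1}$ be an isometry into the spectral subspace
of $a_n$ for $[1/2,1]$ in the first summand, and let the other $v_{n,l}$ be zero. This
defines a representation $\sigma_n$ of $B_n$. In particular, $B_{n-1}\subseteq B_n$.

Let $B=\varinjlim B_n$. By the usual diagonal procedure, the $a_n$ can be chosen to be
dense in the set of positive elements of $B$ of norm one. If $a$ is such an element and
$\norm{a-a_n}<1/4$, then $\sum_lv_{n,l}^*av_{n,l}\geq1/4$. Hence $B$ is simple. It is
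separable and contains $\mathcal O_2$, so it is singly generated (\cite{Nagisa}).

\smallskip
\noindent{\em Perturbing a representation.}
Fix $m$ and $n$. Represent $B_n$ on a separable Hilbert space $H$ in such a way that,
for each $1\leq i\leq n$, the restriction to $B_i$ contains $\sigma_i$. In the second
summand of $K_i\oplus K_i$, the spectral subspace of $a_i$ for $[15/16,1]$ has infinite
dimension. Choose isometries $f_{i,1},\dots,f_{i,N_i}$ from $H$ into this subspace, with
mutually orthogonal ranges. The second summand is invariant under $a_i$ and is
annihilated by every $v_{i,l}^*$. So
\begin{equation}\label{spare}
f_{i,l}^*v_{i,l}=0,\qquad f_{i,l}^*a_iv_{i,l}=0,\qquad f_{i,l}^*a_if_{i,l}\geq\tfrac{15}{16}.
\end{equation}
From now on, let all of these operators act on $H^\infty$.

Let $\eta\in H^\infty$ be a unit vector, and let $w_1,\dots,w_m\in H^\infty$ have length
at most $1/2$. We shall define a new representation $\pi_{\eta,w}$ of $B_n$ on
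$H^\infty$, changing each generator by an operator of rank at most its allowance.

Leave $\mathcal O_2$ and the $x_j$ with $j>m$ unchanged. For $j\leq m$, set
$w_j^\perp=(1-\eta\eta^*)w_j$ and
$$T_j=\eta\eta^*+2w_j^\perp(w_j^\perp)^*,\qquad
Z_j=\mathrm{Re}\langle w_j,\eta\rangle\,\eta\eta^*+w_j^\perp\eta^*+\eta(w_j^\perp)^*.$$
Then $0\leq T_j\leq1$ and $-T_j\leq Z_j\leq T_j$. Therefore
$$\pi_{\eta,w}(x_j)=(1-T_j)^{1/2}x_j(1-T_j)^{1/2}+Z_j$$
is a self-adjoint contraction. It differs from $x_j$ by an operator of rank at most
$4$, and
\begin{equation}\label{hit}
\pi_{\eta,w}(x_j)\eta=w_j-i\,\mathrm{Im}\langle w_j,\eta\rangle\,\eta.
\end{equation}

Suppose that $\pi_{\eta,w}$ has been defined on $B_{i-1}$. Write $a=a_i$,
$a'=\pi_{\eta,w}(a_i)$, and $d=\abs{a'-a}$. Then $d$ is a contraction of rank at most
$r_i$, and $a'\geq a-d$. Form the columns
$$v=(v_{i,l})_l,\qquad f=N_i^{-1/2}(f_{i,l})_l,$$
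and let $a$, $a'$, and $d$ act on each entry of a column. By \eqref{spare}, $f$ is an
isometry with $f^*v=0$, $f^*av=0$, and $f^*af\geq15/16$. Since the $f_{i,l}$ have
orthogonal ranges,
$$\norm{f^*df}\leq\frac1{N_i}\sum_l\mathrm{Tr}(f_{i,l}^*df_{i,l})
\leq\frac{\mathrm{Tr}(d)}{N_i}\leq\frac1{16}.$$
Set
$$Q=\rho(16\,v^*dv),\qquad v'=v(1-Q)^{1/2}+fQ^{1/2}.$$
Then $v'$ is a contraction, and $v'-v$ has rank at most $\mathrm{rank}(Q)\leq N_ir_i$.
By functional calculus, $(1-Q)v^*dv\leq Q/16$. Hence
\begin{align*}
(v')^*av'&\geq\tfrac12(1-Q)+\tfrac{15}{16}Q,\\
(v')^*dv'&\leq2(1-Q)v^*dv+2Q^{1/2}f^*dfQ^{1/2}\leq\tfrac14Q,
\end{align*}
and so $(v')^*a'v'\geq\frac12+\frac3{16}Q\geq\frac12$. Thus the entries of $v'$ satisfy
\eqref{full} with $a'$ in place of $a_i$. We take them as the images of the $v_{i,l}$.
This defines $\pi_{\eta,w}$ on $B_i$, and by induction on $B_n$.

The image of each generator under $\pi_{\eta,w}$ is given by an expression which does
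not depend on $\eta$ or $w$. It is built from the operators $\eta\eta^*$ and $w_j\eta^*$,
finitely many of the original generators, and the $f_{i,l}$, by $*$-algebra operations
and continuous functional calculus of self-adjoint elements. (Extend the square root by
zero to the negative axis.)

\smallskip
\noindent{\em The real rank.}
We claim that $\sum z_j^2$ is not invertible whenever $z_1,\dots,z_m\in B$ are
self-adjoint and $\norm{z_j-x_j}<1/2$. Suppose that it were. After a small
perturbation, we may assume that the $z_j$ are $*$-polynomials in the generators of
some $B_n$. By the preceding paragraph, Lemma \ref{vectors} applies to the operators
$$y_j(\eta,w)=\pi_{\eta,w}(x_j-z_j),$$
which are self-adjoint and have norm at most $1/2$. Given $\eps>0$, choose $\eta$ and
$w$ as in that lemma. As $\langle y_j(\eta,w)\eta,\eta\rangle$ is real, one has
$\abs{\mathrm{Im}\langle w_j,\eta\rangle}\leq\eps$. Then, by \eqref{hit},
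$$\norm{\pi_{\eta,w}(z_j)\eta}\leq\norm{\pi_{\eta,w}(x_j)\eta-w_j}
+\norm{w_j-y_j(\eta,w)\eta}\leq2\eps,\qquad j=1,\dots,m.$$
For small $\eps$ this is incompatible with the invertibility of $\sum z_j^2$, and the
claim follows. Since $m$ was arbitrary, $B$ has infinite real rank.

Finally, for any $z$ as in the claim, some state of $B$ vanishes on $\sum z_j^2$. Its
GNS vector is annihilated by every $z_j$, so $\mathrm C^*(1,z_1,\dots,z_m)$ has a
character. As $B$ has no character, no self-adjoint $m$-tuple within distance less
than $1/2$ of $(x_1,\dots,x_m)$ generates $B$.
\end{proof}

\begin{rem}
The proof of Theorem \ref{transfer} extends states but gives no control over traces. If
$A$ is a $\mathrm{II}_1$ factor, can $B$ in Theorem \ref{main} be chosen to be a
$\mathrm{II}_1$ factor? (If $A$ embeds in a tracial ultraproduct of matrix algebras, the
answer for (1) is yes, by \cite{GR}.) Also, the construction for Theorem \ref{simple}
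uses full free products. Can an algebra with these properties be nuclear?
\end{rem}

\begin{thebibliography}{99}

\bibitem{BCC}
B.~Bouwen, J.~Castillejos, and J.~Curda.
The generator problem for C*-algebras with comparison.
arXiv:2610.13792, 2026.

\bibitem{BP}
L.~G.~Brown and G.~K.~Pedersen.
C*-algebras of real rank zero.
{\em J. Funct. Anal.}, 99:131--149, 1991.

\bibitem{ELN}
G.~A.~Elliott, C.~G.~Li, and Z.~Niu.
A simple separable C*-algebra which is not singly generated.
arXiv:2608.13707, 2026.

\bibitem{ELN2}
G.~A.~Elliott, C.~G.~Li, and Z.~Niu.
On the generators of separable unital C*-algebras.
arXiv:2610.17411, 2026.

\bibitem{GR}
M.~Gerstenhaber and O.~S.~Rothaus.
The solution of sets of equations in groups.
{\em Proc. Nat. Acad. Sci. U.S.A.}, 48:1531--1533, 1962.

\bibitem{Hirsch}
M.~W.~Hirsch.
{\em Differential Topology}.
Graduate Texts in Mathematics 33. Springer-Verlag, 1976.

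\bibitem{Howie}
J.~Howie.
On pairs of $2$-complexes and systems of equations over groups.
{\em J. Reine Angew. Math.}, 324:165--174, 1981.

\bibitem{KT}
A.~Klyachko and A.~Thom.
New topological methods to solve equations over groups.
{\em Algebr. Geom. Topol.}, 17:331--353, 2017.

\bibitem{LS}
P.~K.~Lin and Y.~Sternfeld.
Convex sets with the Lipschitz fixed point property are compact.
{\em Proc. Amer. Math. Soc.}, 93:633--639, 1985.

\bibitem{Lyndon}
R.~C.~Lyndon.
Cohomology theory of groups with a single defining relation.
{\em Ann. of Math. (2)}, 52:650--665, 1950.

\bibitem{Nagisa}
M.~Nagisa.
Single generation and rank of C*-algebras.
In {\em Operator algebras and applications}, Adv. Stud. Pure Math. 38, pages 135--143.
Math. Soc. Japan, Tokyo, 2004.

\bibitem{NT}
M.~Nitsche and A.~Thom.
Universal solvability of group equations.
{\em J. Group Theory}, 25:1--10, 2022.

\bibitem{OAI-groups}
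OpenAI.
Nonsingular systems of equations over arbitrary groups.
Preprint, github.com/openai/math, 2026. (Title quoted from memory.)

\bibitem{Pestov}
V.~G.~Pestov.
Hyperlinear and sofic groups: a brief guide.
{\em Bull. Symbolic Logic}, 14:449--480, 2008.

\bibitem{Ror}
M.~R{\o}rdam.
The real rank of certain simple C*-algebras.
In {\em Advances in operator algebras and mathematical physics}. Theta, Bucharest, 2005.

\bibitem{Toms}
A.~S.~Toms.
Schubert calculus and uniform property $\Gamma$.
arXiv:2606.12188, 2026.

\bibitem{Vill}
J.~Villadsen.
On the stable rank of simple C*-algebras.
{\em J. Amer. Math. Soc.}, 12:1091--1102, 1999.

\bibitem{Zhang}
S.~Zhang.
A property of purely infinite simple C*-algebras.
{\em Proc. Amer. Math. Soc.}, 109:717--720, 1990.

\end{thebibliography}

\end{document}
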